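\documentclass[12pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage[hidelinks]{hyperref}
\usepackage[margin=1in]{geometry}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}

\newcommand{\wone}{{\omega_1}}
\newcommand{\Pow}{\operatorname{P}}
\newcommand{\HFCw}{\mathrm{HFC}_\mathrm{w}}
\newcommand{\sset}[2]{\{\, #1 : #2\, \}}
\newcommand{\sub}{\subseteq}
\newcommand{\res}{\mathord{\upharpoonright}}

\title{A short solution of the D-space Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Tsaban proved that the Continuum Hypothesis yields a regular, hereditarily Lindel\"of space of cardinality $\aleph_1$ that is not a D-space.
We give a short proof from the Baire Category Theorem and the $\Delta$-system Lemma.
In a separate argument, based on a coloring of Moore, we obtain in ZFC an example of cardinality at most the continuum.
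\end{abstract}

\maketitle

\section{Introduction}

All spaces in this paper are Hausdorff.
A \emph{neighborhood assignment} on a space $X$ attaches to each point $x$ an open set $N(x)\ni x$.
The space is a \emph{D-space} if, for each such assignment, some closed discrete set $D\sub X$ satisfies $X=\bigcup_{x\in D}N(x)$.
The question whether regular Lindel\"of spaces must be D-spaces goes back to van Douwen and Pfeffer~\cite{vDP}.
Its history, and that of its hereditarily Lindel\"of version, is told in the surveys~\cite{Eisworth,Gruenhage}.

Aurichi~\cite{Aurichi} showed that Menger spaces are D, so that a counterexample has cardinality at least the dominating number $\mathfrak d$.
Using $\diamondsuit$, Soukup and Szeptycki constructed a Hausdorff hereditarily Lindel\"of space that is not D~\cite{SS12}, and a regular one that is not strongly D~\cite{SS19}.
Recently, Tsaban settled the problem under the Continuum Hypothesis (CH).

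\begin{theorem}[{Tsaban~\cite[Theorem~1.1]{Tsaban}}]\label{thm:main}
CH implies that some regular, hereditarily Lindel\"of space of cardinality $\aleph_1$ is not a D-space.
\end{theorem}

Our main purpose is to give a simpler proof of this theorem.
The proof in~\cite{Tsaban} constructs the points together with a decreasing sequence of $G_\delta$ sets that constrain later points.
It shows that the space is closed under truncations, produces sequences converging to truncations by a closing-off argument, and finally fits each closed discrete set into a point obeying the constraints.

These steps can be dispensed with.
We fix in advance a symmetric $\wone\times\wone$ matrix of zeros and ones, of a classical kind.
The points are its rows, with one change: if the $\alpha$th countable set looks closed and discrete at stage $\alpha$, we add it to row $\alpha$.
The failure of the D-property is then immediate.
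All changes are below the diagonal, and the untouched half of the matrix supplies the accumulation points needed to see that the changes preserve the hereditary Lindel\"of property.
The complete proof is in Sections~\ref{sec:aux} and~\ref{sec:CH}.

Since the matrix is chosen before the space, it is natural to try one that exists in ZFC.
With some additional work, a coloring of Moore~\cite{Moore} serves this purpose.

\begin{theorem}\label{thm:ZFC}
In ZFC, there is a regular, hereditarily Lindel\"of space of cardinality at most $2^{\aleph_0}$ that is not a D-space.
\end{theorem}

The existence of a ZFC example is left open in~\cite{Tsaban}; see also~\cite[Section~1]{Hu}.
Theorem~\ref{thm:ZFC} is proved in Section~\ref{sec:ZFC}, which plays no part in the proof of Theorem~\ref{thm:main}.

\subsection*{Acknowledgments}
We take from Tsaban~\cite{Tsaban} the neighborhood assignment, some notation, and a key observation: a closed discrete set misses infinitely many members of any disjoint family of tuples that accumulates in the space.
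The use of truncations in Section~\ref{sec:ZFC} is also his.
Defeating closed discrete sets one at a time, while keeping the space hereditarily Lindel\"of, is the strategy of Soukup and Szeptycki~\cite{SS12,SS19}.
Lemmas~\ref{lem:matrix}(1) and~\ref{lem:HL}, and the argument for Claim~\ref{cl:acc}, are standard in the theory of HFD and HFC spaces initiated by Hajnal and Juh\'asz~\cite{HJ,Juhasz}.
We include their proofs.

\section{Auxiliary results}\label{sec:aux}

We view $\Pow(\wone)$ as the Cantor cube $2^{\wone}$.
The elements of a set $s\in[\wone]^m$ are denoted $s_0<\dots<s_{m-1}$.
The clopen sets
\[
[b,s]:=\sset{x\sub\wone}{\text{for all $i<m$, }\ s_i\in x\iff i\in b},
\]
for $m<\omega$, $s\in[\wone]^m$, and $b\sub m$, form a base.

A \emph{disjoint family} is an infinite family $F\sub[\wone]^m$ of pairwise disjoint sets, for some $0<m<\omega$.
A set $h\sub\wone$ cuts $F$ into the \emph{pieces} $\sset{s\in F}{h\in[b,s]}$, for $b\sub m$.
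It \emph{splits} $F$ if all pieces are infinite.
For each finite $F_0\sub F$, the open set $\bigcup_{s\in F\setminus F_0}[b,s]$ is dense.
Thus, by the Baire Category Theorem, any countably many countable disjoint families are split by a single set.

\begin{lemma}[CH]\label{lem:matrix}
Let sets $I_\alpha\sub\wone$, for $\alpha<\wone$, be given.
There are sets $h_\alpha\sub\wone$, for $\alpha<\wone$, such that for each countable disjoint family $F\sub[\wone]^m$ and all large enough $\gamma<\wone$:
\begin{enumerate}
\item For each finite set $u\sub\wone\setminus\gamma$ and any sets $b_\xi\sub m$ $(\xi\in u)$, infinitely many $s\in F$ satisfy $h_\xi\in[b_\xi,s]$ for all $\xi\in u$.
\item For each $\alpha\ge\gamma$, if the family $\sset{s\in F}{s\cap I_\alpha=\emptyset}$ is infinite, then $h_\alpha$ splits it.
\end{enumerate}
\end{lemma}

\begin{proof}
List the countable disjoint families as $F_\alpha$, for $\alpha<\wone$.
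At stage $\alpha$, let $\mathcal C_\alpha$ be the countable collection consisting of $F_\alpha$ and, for each $\xi<\alpha$, the members of $\mathcal C_\xi$ and the pieces into which $h_\xi$ cuts them.
Choose $h_\alpha$ to split each $F\in\mathcal C_\alpha$, and also its subfamily $\sset{s\in F}{s\cap I_\alpha=\emptyset}$ whenever that is infinite.

Let $F=F_\beta$ and $\gamma\ge\beta$.
Then (2) is clear.
For (1), go through the elements $\xi\in u$ in increasing order, passing each time to the piece given by $h_\xi$ and $b_\xi$.
This piece is infinite and belongs to all later collections.
\end{proof}

\begin{lemma}\label{lem:HL}
Let $X\sub\Pow(\wone)$.
Suppose that for each uncountable disjoint family $F\sub[\wone]^m$ and each $b\sub m$, countably many of the sets $[b,s]$, for $s\in F$, cover all but countably many points of $X$.
Then $X$ is hereditarily Lindel\"of.
\end{lemma}

\begin{proof}
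Otherwise, there are points $y_\eta\in X$ and basic sets $U_\eta\ni y_\eta$, for $\eta<\wone$, with $y_\zeta\notin U_\eta$ whenever $\eta<\zeta$.
By the $\Delta$-system Lemma, we may assume that $U_\eta=R\cap[b,s^\eta]$, where $R$ and $b$ are fixed and the sets $s^\eta$ form an uncountable disjoint family.
The points $y_\zeta$ are distinct and lie in $R$, so each set $[b,s^\eta]$ contains only countably many of them.
This contradicts the hypothesis.
\end{proof}

\section{Proof of Theorem~\ref{thm:main}}\label{sec:CH}

Using CH, list the countable subsets of $\wone$ as $I_\alpha$, for $\alpha<\wone$, with repetitions allowed and $I_\alpha\sub\alpha$.
Take sets $h_\alpha$ as in Lemma~\ref{lem:matrix}.

We define points $x_\alpha\sub\wone$ by recursion.
Say that $\alpha$ is \emph{accepted} if each point $x_\beta$ with $\beta<\alpha$ has a neighborhood that contains $x_\xi$ for only finitely many $\xi\in I_\alpha$.
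Put
\[
x_\alpha:=\sset{\xi<\alpha}{\xi\in h_\alpha}\ \cup\ \sset{\xi>\alpha}{\alpha\in h_\xi}\ \cup\
\begin{cases}
I_\alpha&\text{if $\alpha$ is accepted,}\\
\emptyset&\text{otherwise.}
\end{cases}
\]
Let $X:=\sset{x_\alpha}{\alpha<\wone}\sub\Pow(\wone)$, a regular space.
Note that $\alpha\notin x_\alpha$, and that
\begin{equation}\label{eq:above}
\xi\in x_\alpha\iff\alpha\in h_\xi\qquad(\alpha<\xi).
\end{equation}
By Lemma~\ref{lem:matrix}(1) with $m=1$, each countably infinite set of indices meets both $h_\xi$ and its complement for all large $\xi$.
Hence the map $\alpha\mapsto x_\alpha$ is finite-to-one, and $|X|=\aleph_1$.

For a disjoint family $F$ and $t\in F$, let $F_{<t}$ be the countable family $\sset{s\in F}{\max s<\min t}$.

\begin{claim}\label{cl:acc}
Each uncountable disjoint family $F\sub[\wone]^m$ has a member $t$ such that, for each finite set $u\sub\wone$, infinitely many $s\in F_{<t}$ satisfy
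\begin{equation}\label{eq:close}
x_{s_i}\cap u=x_{t_i}\cap u\quad\text{for all }i<m.
\end{equation}
\end{claim}

\begin{proof}
Suppose that for each $t\in F$ this fails for some finite set $u_t$.
Shrinking $F$, we may assume that the sets $u_t$ form a $\Delta$-system with root $r$, and that the traces $x_{t_i}\cap r$ do not depend on $t$.
Fix a countably infinite family $F'\sub F$, and take $\gamma$ as in Lemma~\ref{lem:matrix} for $F'$, with $\bigcup F'\sub\gamma$.
Pick $t\in F$ such that $t$ and $u_t\setminus r$ are disjoint from $\gamma$.
Then $F'\sub F_{<t}$.

Apply Lemma~\ref{lem:matrix}(1) to the sets $b_\xi:=\sset{i<m}{\xi\in x_{t_i}}$, for $\xi\in u_t\setminus r$.
By~\eqref{eq:above}, we get infinitely many $s\in F'$ such that each $x_{s_i}$ agrees with $x_{t_i}$ on $u_t\setminus r$.
These points agree on $r$ as well, contrary to the choice of $u_t$.
\end{proof}

\begin{claim}\label{cl:HL}
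$X$ is hereditarily Lindel\"of.
\end{claim}

\begin{proof}
Let $F$ and $b$ be as in Lemma~\ref{lem:HL}.
Take $t$ as in Claim~\ref{cl:acc}, and $\gamma>\max t$ as in Lemma~\ref{lem:matrix} for the family $F_{<t}$.
It suffices to find, for each $\alpha\ge\gamma$, a set $s\in F_{<t}$ with $x_\alpha\in[b,s]$.

If $\alpha$ is not accepted, then $x_\alpha$ agrees with $h_\alpha$ below $\alpha$, and Lemma~\ref{lem:matrix}(1) provides $s$.

If $\alpha$ is accepted, there is a finite set $u$ such that, for each $i<m$, only finitely many $\xi\in I_\alpha$ satisfy $x_\xi\cap u=x_{t_i}\cap u$.
Infinitely many $s\in F_{<t}$ satisfy~\eqref{eq:close}, and as they are pairwise disjoint, only finitely many of these meet $I_\alpha$.
By Lemma~\ref{lem:matrix}(2), there is $s\in F_{<t}$ with $s\cap I_\alpha=\emptyset$ and $h_\alpha\in[b,s]$.
Since $x_\alpha$ agrees with $h_\alpha$ on $s$, we have $x_\alpha\in[b,s]$.
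\end{proof}

\begin{claim}
$X$ is not a D-space.
\end{claim}

\begin{proof}
For each $x\in X$, fix an index $\xi(x)$ with $x=x_{\xi(x)}$, and let
$N(x):=\sset{y\in X}{\xi(x)\notin y}$.
This is a neighborhood assignment.
Let $D\sub X$ be closed and discrete.
By Claim~\ref{cl:HL} it is countable, so $\sset{\xi(x)}{x\in D}=I_\alpha$ for some $\alpha$.
Each point of $X$ has a neighborhood with at most one point of $D$, so $\alpha$ is accepted.
Thus $I_\alpha\sub x_\alpha$, that is, $x_\alpha\notin\bigcup_{x\in D}N(x)$.
\end{proof}

Theorem~\ref{thm:main} is proved.
\qed

\section{Proof of Theorem~\ref{thm:ZFC}}\label{sec:ZFC}

We now work in ZFC.
The lower half of the matrix is replaced by the following coloring, and truncations take over the role of the upper half.
The statement is the case $l=1$ of the cited theorem.

\begin{theorem}[{Moore~\cite[Theorem~5.3]{Moore}}]\label{thm:Moore}
There is a function $o^*\colon[\wone]^2\to\omega$ such that, for each uncountable disjoint family $A\sub[\wone]^k$, each uncountable set $B\sub\wone$, and each $\chi\colon k\to2$, there are $a\in A$ and $\beta\in B$ with $a\sub\beta$ and $o^*(a_j,\beta)=\chi(j)$ for all $j<k$.
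\end{theorem}

Define $c_\beta\colon\beta\to\omega$ by letting $c_\beta(\xi)$ be the least $n$ with $o^*(\omega\cdot\xi+n,\omega\cdot\beta)=1$, or $0$ if there is none.
For $\chi\colon k\to\omega$ and $a\in[\beta]^k$, say that $\beta$ \emph{realizes $\chi$ on $a$} if $c_\beta(a_j)=\chi(j)$ for all $j<k$.
For $A$ and $B$ as above and any $\chi\colon k\to\omega$, some $\beta\in B$ realizes $\chi$ on some $a\in A$.
To see this, apply Theorem~\ref{thm:Moore} to the sets $\sset{\omega\cdot a_j+n}{j<k,\ n\le\chi(j)}$ and the ordinals $\omega\cdot\beta$, asking for the value $1$ where $n=\chi(j)$ and $0$ elsewhere.

Below, a \emph{model} is a countable elementary submodel of a large enough $H(\theta)$ that contains the sequence $\langle c_\beta:\beta<\wone\rangle$.

\begin{lemma}\label{lem:reflect}
Let $M$ be a model and $\delta:=M\cap\wone$.
Suppose that a family $A\sub[\wone]^k$ belongs to $M$ and has a member disjoint from $\delta$.
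Then each countable ordinal $\beta\ge\delta$ realizes each $\chi\colon k\to\omega$ on some member of $A\cap M$.
\end{lemma}

\begin{proof}
The case $k=0$ is trivial.
Let $k>0$, and suppose that the assertion fails for some $\beta$ and $\chi$.
Then for each $\gamma<\delta$, the family $A$ has a member disjoint from $\gamma$, and some countable ordinal $\beta'\ge\gamma$ realizes $\chi$ on no member of $A\cap[\gamma]^k$.
By elementarity, this holds for all $\gamma<\wone$.
By recursion on $\eta<\wone$, choose $a^\eta\in A$ above all $\beta_\zeta$ with $\zeta<\eta$, and then $\beta_\eta>\max a^\eta$ that realizes $\chi$ on no $a^\zeta$ with $\zeta\le\eta$.
The family $\sset{a^\eta}{\eta<\wone}$ and the set $\sset{\beta_\eta}{\eta<\wone}$ contradict the property just derived from Theorem~\ref{thm:Moore}.
\end{proof}

Each point needs a coordinate of its own, and there may be more than $\aleph_1$ points.
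We therefore arrange the coordinates in $\wone$ levels, and let a color name a subset of a level.

Let $Z_\xi$ be the set of functions from $\xi$ to $\omega$, let $Z:=\bigcup_{\xi<\wone}Z_\xi$, and write $\ell(z)$ for the length (domain) of $z\in Z$.
For each $\xi<\wone$, let $\sset{C_{\xi,n}}{n<\omega}$ be the Boolean algebra of subsets of $Z_\xi$ generated by the sets $\sset{z\in Z_\xi}{z(\eta)=j}$, for $\eta<\xi$ and $j<\omega$.
For $y\in Z$, let
\[
S(y):=\bigcup_{\xi<\ell(y)}C_{\xi,y(\xi)}.
\]
All elements of $S(y)$ are shorter than $y$, so $y\notin S(y)$.

A set $E\sub Z$ \emph{approaches} $p\in Z$ if, for each finite set $v\sub\ell(p)$, some $z\in E$ with $\ell(z)<\ell(p)$ extends $p\res v$.
Define $T\sub Z$ by recursion on length: $y\in T$ if and only if there is a countable ordinal $\beta\ge\ell(y)$ such that the symmetric difference
\[
E(y,\beta):=S(y)\mathbin{\triangle}S(c_\beta\res\ell(y))
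\]
approaches no $p\in T$ with $\ell(p)<\ell(y)$.
Since $E(y\res\gamma,\beta)\sub E(y,\beta)$ for $\gamma\le\ell(y)$, the set $T$ is closed under initial segments.

Put $\hat y:=S(y)\cap T$, and let $Y:=\sset{\hat y}{y\in T}$, a subspace of the Cantor cube $\Pow(T)$.
It is regular, and $|Y|\le2^{\aleph_0}$.
We denote basic subsets of $\Pow(T)$ by $[b,s]$ as before, now for tuples $s\in T^m$.

\begin{claim}\label{cl:YHL}
$Y$ is hereditarily Lindel\"of.
\end{claim}

\begin{proof}
Let $\mathcal U$ be a family of basic sets.
We seek a countable subfamily covering $Y\cap\bigcup\mathcal U$.
Take a model $M$ containing $\mathcal U$, $T$, and $\langle C_{\xi,n}:\xi<\wone,\ n<\omega\rangle$, and let $\delta:=M\cap\wone$.
The map $y\mapsto\hat y$ is continuous on each level $T\cap Z_\xi$, which is second countable in the product topology.
Thus the subspace $\sset{\hat y}{y\in T,\ \ell(y)\le\delta}$ is hereditarily Lindel\"of.
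It remains to show that if $y\in T$, $\ell(y)>\delta$, and $\hat y\in[b,t]\in\mathcal U$, then $\hat y$ lies in a member of $\mathcal U\cap M$.
We may assume that the entries $t_0,\dots,t_{m-1}$ are distinct.

Let $\beta$ witness that $y\in T$.
Let $\xi_0<\dots<\xi_{k-1}$ list those lengths $\ell(t_i)$ that are at least $\delta$.
Our algebras separate points, so there is $\chi\colon k\to\omega$ such that, whenever $\ell(t_i)=\xi_j$, we have $t_i\in C_{\xi_j,\chi(j)}\iff i\in b$.
For each $i$ with $\ell(t_i)\ge\delta$, the truncation $t_i\res\delta$ is in $T$ and is shorter than $y$, so $E(y,\beta)$ does not approach it.
Fix a finite set $v\sub\delta$ such that, for all these $i$, no element of $E(y,\beta)$ of length less than $\delta$ extends $t_i\res v$.

Let $A$ be the family of all $a\in[\wone]^k$ for which there is $s\in T^m$ such that $[b,s]\in\mathcal U$ and, for each $i<m$:
\begin{enumerate}
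\item If $\ell(t_i)=\xi<\delta$, then $\ell(s_i)=\xi$, and $s_i\in C_{\xi,y(\xi)}\iff i\in b$.
\item If $\ell(t_i)=\xi_j$, then $\ell(s_i)=a_j$, $s_i$ extends $t_i\res v$, and $s_i\in C_{a_j,\chi(j)}\iff i\in b$.
\end{enumerate}
These conditions depend on $t$ and $y$ only through finitely many natural numbers and ordinals below $\delta$, so $A\in M$.
The tuple $t$ witnesses that $\{\xi_0,\dots,\xi_{k-1}\}\in A$.
By Lemma~\ref{lem:reflect}, the ordinal $\beta$ realizes $\chi$ on some $a\in A\cap M$.
Take a witness $s\in M$ for $a$.

In case (1), we have $s_i\in S(y)\iff i\in b$ directly.
In case (2), the choice of $v$ gives $s_i\notin E(y,\beta)$, and so
\[
s_i\in S(y)\iff s_i\in C_{a_j,c_\beta(a_j)}=C_{a_j,\chi(j)}\iff i\in b.
\]
Hence $\hat y\in[b,s]\in\mathcal U\cap M$.
\end{proof}

\begin{claim}
$Y$ is not a D-space.
\end{claim}

\begin{proof}
Represent each point of $Y$ as $\hat y$ for one chosen $y\in T$, and assign to it the neighborhood $\sset{x\in Y}{y\notin x}$.
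Let $D\sub T$ be the set of representatives of a closed discrete subset of $Y$.
By Claim~\ref{cl:YHL}, it is countable.
We must find $y\in T$ with $D\sub S(y)$.

First, $D$ approaches no $p\in T$.
Otherwise, write $\ell(p)$ as an increasing union of finite sets $v_n$, and pick $d_n\in D$ shorter than $p$ and extending $p\res v_n$.
Each $d$ occurs only finitely often in this sequence, since $\ell(d)\in v_n$ for large $n$.
By the definition of $S$, we have $\hat d_n\to\hat p$, which is impossible for a closed discrete set.

Next, we enlarge $D$ to a set whose levels are named by colors.
Fix $\alpha<\wone$ above the lengths of all elements of $D$.
As $\alpha$ is countable, there are finite sets $w_\xi\sub\alpha\times\omega$, for $\xi<\alpha$, such that each element of $\alpha\times\omega$ lies in $w_\xi$ for all but finitely many $\xi$.
Identifying functions with their graphs, let
\[
E_\xi:=\sset{z\in Z_\xi}{z\cap w_\xi=d\cap w_\xi\text{ for some }d\in D\cap Z_\xi},
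\qquad E:=\bigcup_{\xi<\alpha}E_\xi\supseteq D.
\]
Since $w_\xi$ is finite, $E_\xi$ belongs to the algebra on $Z_\xi$.

If $E$ approaches $p$, then so does $D$.
Indeed, in this case $\ell(p)\le\alpha$.
Given a finite set $v\sub\ell(p)$, let $v'$ consist of $v$ and the finitely many $\xi<\ell(p)$ with $p\res v\not\sub w_\xi$.
Take $z\in E$ of length $\xi<\ell(p)$ extending $p\res v'$.
Then $\xi\notin v'$, so $p\res v\sub z\cap w_\xi\sub d$ for some $d\in D\cap Z_\xi$.

Thus $E$ approaches no element of $T$.
Choose $y\in Z_\alpha$ with $C_{\xi,y(\xi)}=C_{\xi,c_\alpha(\xi)}\cup E_\xi$ for all $\xi<\alpha$.
Then $E(y,\alpha)\sub E$, so $y\in T$, and $D\sub E\sub S(y)$.
\end{proof}

Theorem~\ref{thm:ZFC} is proved.
\qed

\section{Conclusion}

The space $X$ of Section~\ref{sec:CH} has two further properties.
By Claim~\ref{cl:acc} with $m=1$, it has no left-separated sequence of length $\wone$, so it is hereditarily separable.
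The CH example of~\cite{Tsaban}, in contrast, is not separable.
Also, the proof of Claim~\ref{cl:HL} shows that $X$ is an $\HFCw$ space in the sense of Juh\'asz~\cite{Juhasz}.
Non-D spaces of this kind are obtained in~\cite{Tsaban} from $\diamondsuit$, and we see that CH is enough.

Regular Lindel\"of spaces are paracompact.
Thus Theorem~\ref{thm:ZFC} shows, with no extra axioms, that none of paracompactness, subparacompactness, metacompactness, and screenability implies the D-property for regular spaces; these implications are asked about in~\cite{Eisworth}.

Tsaban~\cite{Tsaban} announces that CH can be weakened to $\mathfrak d=\aleph_1$ in Theorem~\ref{thm:main}.
Our arguments do not give this refinement, and we do not know whether ZFC provides an example of cardinality exactly $\mathfrak d$.

\end{document}
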